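\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathsf E}
\newcommand{\se}{\mathsf e}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gq}{\mathfrak q}
\newcommand{\ba}{\mathbf a}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\pa}{\partial}
\newcommand{\Ups}{\Upsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
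\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Nonlinear stability of Kerr-Newman-de Sitter black holes coupled to Dirac fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that slowly rotating Kerr-Newman-de Sitter black holes of any subextremal charge are
nonlinearly stable as solutions of the Einstein-Maxwell-Dirac equations. No symmetry is assumed,
and the mass and the charge of the Dirac field are arbitrary. The same conclusion holds for every
subextremal black hole, whatever its rotation, that is mode stable for the source-free
Einstein-Maxwell equations. The proof combines a resonance expansion with an energy estimate whose
growth rate does not depend on the number of derivatives. It needs no constraint damping.
\end{abstract}

\section{Introduction.}

\subsection{Background.}\label{ss-back}
The Kerr-Newman-de Sitter (KN-dS) family describes charged rotating black holes in a universe with
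cosmological constant $\Lambda>0$. We fix $\Lambda$ and label the members of the family by
$b=(M,\ba,Q)\in\R^5$, with $M>0$ and $a=|\ba|$. In Boyer-Lindquist coordinates
$(\hat t,r,\vt,\hat\vp)$ with polar axis $\ba$, the metric and the potential are
\begin{align*}
g_b&=-\frac{\Delta_r}{\rho^2}\Big[d\hat t-\frac{a\sin^2\vt}{E}d\hat\vp\Big]^2
+\frac{\rho^2}{\Delta_r}dr^2+\frac{\rho^2}{\Delta_\vt}d\vt^2
+\frac{\Delta_\vt\sin^2\vt}{\rho^2}\Big[a\,d\hat t-\frac{r^2+a^2}{E}d\hat\vp\Big]^2,\\
\hat A_b&=-\frac{Qr}{\rho^2}\Big[d\hat t-\frac{a\sin^2\vt}{E}d\hat\vp\Big],
\end{align*}
where $\rho^2=r^2+a^2\cos^2\vt$, $E=1+\Lambda a^2/3$ and
$$\Delta_r=(r^2+a^2)\Big(1-\frac{\Lambda r^2}{3}\Big)-2Mr+Q^2,\qquad
\Delta_\vt=1+\frac{\Lambda a^2\cos^2\vt}{3}.$$
We call $b$ \emph{subextremal} if $\Delta_r$ has four simple roots $r_n<0\le r_c<r_-<r_+$. The event
horizon is at $r_-$ and the cosmological horizon is at $r_+$.

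Let $r_0$ be the zero of $\Delta_r'$ in $(r_-,r_+)$, and put $\Omega=aE/(r_0^2+a^2)$. We choose a
smooth function $f(r)$ such that, in a neighborhood of $[r_-,r_+]$,
\begin{equation}\label{f}
f(r_\pm)=\pm1,\qquad f\Delta_r'\le0,\qquad \frac{1-f^2}{\Delta_r}>\frac1{r^2}.
\end{equation}
We then define coordinates $t,\vp$ and a new gauge by
$$\hat t=t+\int\frac{f(r^2+a^2)}{\Delta_r}dr,\qquad
\hat\vp=\vp+\Omega t+\int\frac{faE}{\Delta_r}dr,\qquad
A_b=\hat A_b+\frac{Qrf}{\Delta_r}dr.$$
Fix a subextremal $b_0$ and a small $d>0$. We work on $\R_t\times X$, where
$$X=\{x\in\R^3;\ r_-(b_0)-d\le |x|\le r_+(b_0)+d\},\qquad r=|x|.$$
For $b$ near $b_0$ the pair $\Phi_b=(g_b,A_b)$ is smooth on $X$, independent of $t$ and smooth in
$b$. The slices $t=\mathrm{const}$ are spacelike, and so is $\R\times\pa X$, through which future
causal curves can only leave. These facts and the existence of $f$ are checked in Section
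\ref{ss-coord}.

Given a metric $g$ near $g_b$, let $e_0,\dots,e_3$ be the frame obtained from
$-\nabla t,\pa_{x^1},\pa_{x^2},\pa_{x^3}$ by the Gram-Schmidt process. Let $\gamma^i$ be Dirac
matrices with $\gamma^i\gamma^j+\gamma^j\gamma^i=2\,\mathrm{diag}(-1,1,1,1)^{ij}$, where $\gamma^0$ is
anti-Hermitian and the others are Hermitian. For $\C^4$-valued $\psi$ we put
$\langle\psi,\psi'\rangle=i\psi^*\gamma^0\psi'$ and
$$\nabla_\mu\psi=\pa_\mu\psi-\tfrac14g(\nabla_\mu e_i,e_j)\gamma^i\gamma^j\psi-i\gq A_\mu\psi,
\qquad D=\gamma^\mu\nabla_\mu,\qquad\gamma^\mu=e_i^\mu\gamma^i.$$
The Einstein-Maxwell-Dirac equations for a field of mass $\gm\in\R$ and charge $\gq\in\R$ are
\begin{equation}\label{EMD}
\Ric-\Lambda g=2T-(\tr T)g,\qquad \nabla^\mu F_{\mu\nu}=-\gq J_\nu,\qquad (D-\gm)\psi=0,
\end{equation}
where $F=dA$, $J^\mu=i\langle\psi,\gamma^\mu\psi\rangle$ and
$$T_{\mu\nu}=F_{\mu\kappa}F_\nu{}^\kappa-\tfrac14g_{\mu\nu}F_{\kappa\sigma}F^{\kappa\sigma}
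+\Re\langle\psi,\gamma_{(\mu}\nabla_{\nu)}\psi\rangle.$$
Each $(\Phi_b,0)$ is a solution.

An \emph{initial data set} consists of the following smooth objects on $\{0\}\times X$: the induced
metric, the second fundamental form, the pull-back of $A$, the electric field and the spinor. They
are required to satisfy the constraints, that is, the normal components of the Einstein and Maxwell
equations, with the normal derivative of $\psi$ given by the Dirac equation.

\subsection{Quasi-normal modes and stability.}
A \emph{generalized mode} of frequency $\lambda$ of a stationary linear equation is a solution
$e^{-i\lambda t}\sum_{j=0}^kt^jv_j(x)$ that is smooth on $\R\times X$. For $k=0$ it is a
\emph{quasi-normal mode}, and $\lambda$ is a \emph{resonance}.

Dyatlov \cite{Dy11,Dy12} described the resonances of scalar waves on slowly rotating Kerr-de Sitter
black holes. Iantchenko \cite{Ia} did so for massive charged Dirac fields on slowly rotating KN-dS
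black holes, and obtained a resonance expansion for massless fields without rotation \cite{Ia2}.
Spectral and scattering theory for the Dirac operator is developed in \cite{BC,DN}. In all these
papers the field does not act on the geometry. The interest of its resonances rests on the
expectation that a perturbed black hole settles down, so that the test field picture becomes correct
at late times. Our aim is to prove this for Dirac fields.

Without matter, the nonlinear theory grew out of the microlocal method of Vasy \cite{Va}. Hintz and
Vasy \cite{HV18} proved the stability of slowly rotating Kerr-de Sitter black holes, and Fang
\cite{Fa} gave a second proof. Hintz \cite{Hi18} treated slowly rotating KN-dS black holes for the
source-free Einstein-Maxwell equations, and remarked that a neutral scalar field can be added.
Building on \cite{PV}, Hintz, Petersen and Vasy \cite{HPV} proved that every subextremal Kerr-de
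Sitter black hole is nonlinearly stable in vacuum if it is mode stable. Mode stability at large
rotation has recently been studied for scalar fields on Kerr-de Sitter \cite{Hi26a} and for
Kerr-Newman black holes with $\Lambda=0$ \cite{Hi26b}.

For the Einstein-Dirac equations, global results are available near Minkowski space \cite{Ch,LMZ}
and, for massless fields in spherical symmetry, near the Schwarzschild black hole \cite{Tr}. We know
of no earlier stability theorem for a black hole coupled to a Dirac field without symmetry.

\section{Main results.}

\begin{theorem}\label{Th1}
Let $\gm,\gq\in\R$ and let $b_0=(M,0,Q)$ be subextremal. There exist $N\in\mathbb N$ and
$\alpha,\ve_*,C>0$ with the following property. Suppose that an initial data set lies at distance
$\ve<\ve_*$ in $H^N(X)$ from the data of $(\Phi_{b_0},0)$. Then it is attained by a smooth solution
$(g,A,\psi)$ of \eqref{EMD} on $[0,\infty)\times X$, and there is $b$ with $|b-b_0|\le C\ve$ such that
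\begin{equation}\label{decay}
|g-g_b|+|A-A_b|+|\psi|\le C\ve e^{-\alpha t}.
\end{equation}
All derivatives of $g-g_b$, $A-A_b$ and $\psi$ are also $\mathcal O(e^{-\alpha t})$.
\end{theorem}

The admissible data include all small perturbations of the slowly rotating black holes near $b_0$.
To state the result for arbitrary rotation, write $\Phi_b'\beta=\pa_s\Phi_{b+s\beta}|_{s=0}$. For a
pair $V=(V_1,V_0)$ of a vector field and a function, let
$$G_bV=(\mathcal L_{V_1}g_b,\ \iota_{V_1}dA_b+dV_0)$$
be the corresponding pure gauge perturbation.

\begin{definition}\label{MS}
We call $b_0$ \emph{mode stable} if every generalized mode with $\Im\lambda\ge0$ of the source-free
Einstein-Maxwell equations, linearized at $\Phi_{b_0}$, equals $\Phi_{b_0}'\beta+G_{b_0}V$ for some
$\beta\in\C^5$ and some smooth $V$.
\end{definition}

\begin{theorem}\label{Th2}
The conclusion of Theorem \ref{Th1} holds for all $\gm,\gq\in\R$ and every subextremal
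$b_0=(M,\ba,Q)$ that is mode stable.
\end{theorem}

Hintz proved that every subextremal $b_0=(M,0,Q)$ is mode stable in this sense
\cite[\S1.1.1, item (4), and \S5]{Hi18}. His presentation of the family differs from ours by
$b$-dependent changes of coordinates and gauge, which change $\Phi'_{b_0}\beta$ by pure gauge terms.
Theorem \ref{Th1} is therefore a case of Theorem \ref{Th2}.

\begin{theorem}\label{Th3}
1) For every subextremal black hole and all $\gm,\gq\in\R$, the linear Dirac equation has no
resonances in $\Im\lambda\ge0$, and its smooth solutions decay exponentially.

2) In Theorems \ref{Th1} and \ref{Th2}, suppose that all smooth solutions of the linear Dirac
equation on the final black hole $b$ are $\mathcal O(e^{-\nu t})$ in $L^2(X)$. Then $\psi$ and all
its derivatives are $\mathcal O(e^{-\nu't})$ for every $\nu'<\nu$.
\end{theorem}

\begin{remark}
We do not prove mode stability at large rotation, so in that regime Theorem \ref{Th2} is
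conditional. The condition concerns one black hole and does not involve the Dirac field. For
$\psi=0$ the theorem extends the result of \cite{HPV} to charged black holes.
\end{remark}

\begin{remark}
No smallness of $\gq$ or $\gm$ is required. By contrast, charged scalar fields can grow
exponentially on KN-dS black holes \cite{BH}.
\end{remark}

The proof advances over time intervals whose lengths grow geometrically. At the start of each
interval we use the resonance expansion to choose a change of $b$ and a gauge source which cancel
the physical non-decaying modes. The modes that violate the gauge condition are not removed. Their
amplitudes are quadratically small, because we only deal with exact solutions of \eqref{EMD}. The
derivatives lost at the trapped set are recovered by interpolation with a high order energy estimate.

Several ingredients come from earlier work. Finite-dimensional gauge sources and the adjustment of
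$b$ are from \cite{HV18}, and the rotating coordinate $\vp$ is from \cite{PV}. Decay with loss of
derivatives is combined with a lossless top order estimate in \cite{Fa,DHRT}. Our energy estimate
uses the red-shift commutation of \cite{DR} and the Carter operator, as in \cite{AB}.

\medskip
\noindent{\bf Plan of the paper.}
Section \ref{s-prel} describes the null geodesics and reduces \eqref{EMD} to a system of wave
equations. Section \ref{s-res} gives a resonance expansion for the linearized system, uniformly in
$b$. Section \ref{s-dirac} excludes non-decaying Dirac modes, and Section \ref{s-lin} deals with the
remaining ones. The energy estimate is proved in Section \ref{s-energy}. Section \ref{s-comb}
combines the two estimates and proves the theorems.

\section{Preliminaries.}\label{s-prel}

Constants are uniform for $b$ near $b_0$. We write
$$\|u(t)\|_s=\|u(t)\|_{H^s(X)}+\|\pa_tu(t)\|_{H^{s-1}(X)}.$$

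\subsection{Coordinates.}\label{ss-coord}
If $r_c>0$, then $r_n=-(r_c+r_-+r_+)$ gives
$$\frac{2M}{a^2+Q^2}=-\frac{\Delta_r'(0)}{\Delta_r(0)}
=\frac1{r_c}+\frac1{r_-}+\frac1{r_+}+\frac1{r_n}>\frac1{r_-}.$$
If $r_c=0$, then $a=Q=0$. In both cases $\Delta_r<r^2$ on $[r_-,r_+]$. So \eqref{f} holds for $b_0$
with a function $f$ that has the sign of $r-r_0$, is steep at $r_\pm$ and satisfies
$f^2<1-\Delta_r/r^2$ in between. For nearby $b$ we compose $f$ with the quadratic polynomial that
maps $r_-,r_0,r_+$ to their values at $b_0$.

Write $x=r\omega$, and write covectors as $\tau\,dt+\xi\,dr+\eta$ with $\eta\in T^*_\omega\mathbb S^2$.
Put
$$\ell=a\eta_\vp=\eta(\ba\times\omega),\qquad \hat\tau=\tau-\frac{E\ell}{r_0^2+a^2},\qquad
K=(r^2+a^2)\hat\tau+E\ell.$$
The dual metric of $g_b$ is $\rho^{-2}p$, where
\begin{align}
p&=\Delta_r\xi^2-2fK\xi-\frac{1-f^2}{\Delta_r}K^2+\cC,\label{p}\\
\cC&=\Delta_\vt\eta_\vt^2+\frac{(a\hat\tau\sin^2\vt+E\eta_\vp)^2}{\Delta_\vt\sin^2\vt}
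=\Delta_\vt|\eta|^2+\frac{a^2\hat\tau^2\sin^2\vt+2E\hat\tau\ell+\frac\Lambda3(E+\Delta_\vt)\ell^2}{\Delta_\vt}.
\nonumber
\end{align}
Since $a\cos\vt=\ba\cdot\omega$, this is smooth in $(x,b)$, also at $\ba=0$. The same is true of
$A_b=-Qr\rho^{-2}[dt-E^{-1}a\sin^2\vt\,(d\vp+\Omega\,dt)]$.

By \eqref{f} we have $p(dt)<a^2-(r^2+a^2)^2/r^2<0$. Beyond the horizons $p(dr)=\Delta_r<0$. The
future timelike field $n=-\nabla t$ satisfies
\begin{equation}\label{n}
\rho^2n=f(r^2+a^2)\pa_r+\text{(a smooth combination of $\pa_t$ and $a\pa_\vp$)},
\end{equation}
so it points out of $X$ on $\pa X$.

The functions $\tau,\ell,\cC$ Poisson commute with each other and with $p$. The form $\cC\ge0$ is
positive definite in $\eta$ when $\tau=0$. If $\cC=K=0$, then $K=\rho^2\hat\tau$ shows that
$\tau=0$ and $\eta=0$.

\subsection{Null geodesics.}\label{ss-flow}
The results of this subsection extend those of \cite{PV} to $Q\neq0$. In the exterior region
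$r_-<r<r_+$ we have
$$p=\Delta_r\hat\xi^2-W+\cC,\qquad \hat\xi=\xi-fK/\Delta_r,\qquad W=K^2/\Delta_r.$$

\begin{lemma}\label{L-W}
Fix $\tau,\ell$ with $K\not\equiv0$. Every critical point of $W$ in $(r_-,r_+)$ is a non-degenerate
minimum. In particular there is at most one.
\end{lemma}

\begin{proof}
Let $r_*$ be a critical point. If $K(r_*)=0$, then $K'(r_*)\ne0$ and the claim is clear. Otherwise
$K^2-W(r_*)\Delta_r$ is a polynomial of degree four without cubic term. It has a double root at
$r_*$ and is non-negative at $r_\pm$. If $W''(r_*)\le0$, it follows that all four roots, counted with
multiplicity, lie in $[r_-,r_+]$. This is impossible, since their sum is zero.
\end{proof}

Let $\mathcal N_\pm$ be the conormal bundles of the horizons. Let $\cT$ be the set of non-zero null
covectors over the exterior region with $\hat\xi=\pa_rW=0$. We identify points that differ by a
translation in $t$, and we parametrize bicharacteristics by $t$.

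\begin{lemma}\label{L-flow}
1) At fibre infinity, $\mathcal N_\pm$ are non-degenerate radial sources for increasing $t$.

2) The set $\cT$ is compact modulo dilations, and $\tau\ne0$ on it. It is symplectic and normally
hyperbolic within the characteristic set, with smooth stable and unstable manifolds of codimension
one that depend smoothly on $b$.

3) As $t$ decreases, a null bicharacteristic outside $\mathcal N_\pm$ tends to $\mathcal N_\pm$ at
fibre infinity or to $\cT$. As $t$ increases, it leaves $X$ or tends to $\cT$. If it tends to $\cT$ in
both directions, it lies in $\cT$.
\end{lemma}

\begin{proof}
1) If $p=0$ and $|\xi|\gg|(\tau,\eta)|$, then $r$ is close to $r_-$ or $r_+$, and \eqref{p} gives
\begin{equation}\label{red}
\frac{d\log|\xi|}{dt}=\frac{-\pa_rp}{\xi\,\pa_\tau p}=-\frac{|\Delta_r'(r_\pm)|}{2(r_\pm^2+a^2)}+o(1).
\end{equation}
The quantity $\tau^2+\cC\asymp|(\tau,\eta)|^2$ is conserved. So $(\tau^2+\cC)/\xi^2$ increases
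exponentially, which is the claim.

Outside $\mathcal N_\pm$ we normalize $\tau^2+\cC=1$. Put $R=K^2-\cC\Delta_r$. On $p=0$ we have
\begin{equation}\label{newton}
(H_pr)^2=4R(r),\qquad H_p^2r=2R'(r).
\end{equation}
Beyond the horizons $R>0$. If $R(r_\pm)=0$, then $K=0$ and $\cC>0$. Such a zero is simple, and $R<0$
on its exterior side.

2) On $\cT$ we have $R=R'=0$, so $\cT$ stays away from the horizons and is compact. Also $K\ne0$ on
$\cT$, since $W=\cC$ there. If $\tau=0$, then $K=\Omega\eta_\vp(r_0^2-r^2)$, and by Lemma \ref{L-W}
the function $W$ has no critical point with $K\ne0$. Thus $\tau\neq0$ on $\cT$.

Near $\cT$ the critical point $r_*(\tau,\ell)$ is smooth, and so are the functions
$$\phi_\pm=\hat\xi\pm\operatorname{sgn}(r-r_*)\big((W(r)-W(r_*))/\Delta_r\big)^{1/2}.$$
They satisfy $\{\phi_+,\phi_-\}\ne0$ on $\cT$. We have $p=\Delta_r\phi_+\phi_-+(\cC-W(r_*))$, and the
last term Poisson commutes with $\phi_\pm$. Hence $H_p\phi_\pm=\{\Delta_r\phi_\mp,\phi_\pm\}\phi_\pm$.
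The two coefficients are non-zero and of opposite signs on $\cT=\{\phi_+=\phi_-=p=0\}$. This proves 2).

3) A bicharacteristic cannot leave $X$ as $t$ decreases. Consider a half-trajectory that stays in
$X$. By \eqref{red}, either $\xi$ is bounded, or $t$ decreases and the trajectory tends to
$\mathcal N_\pm$. If $\xi$ is bounded, the parameter of $H_p$ runs over a half-line. By
\eqref{newton}, $r$ then oscillates between two simple zeros of $R$ or tends to a multiple zero. In
the first case both zeros lie in $(r_-,r_+)$ and $W$ has a maximum between them, contrary to Lemma
\ref{L-W}. In the second case the trajectory tends to $\cT$. In that case $R>0$ on
$(r_-,r_+)\setminus\{r_*\}$, so $r$ is strictly monotone unless $r\equiv r_*$. This gives the last
claim.
\end{proof}

\subsection{Reduction to a system of wave equations.}\label{ss-red}
Let $\Phi^0=(g^0,A^0)$ be a smooth reference pair, and let $\theta$ be a smooth pair of a 1-form and
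a function. For $\Phi=(g,A)$ define
$$\Ups(\Phi;\Phi^0)=\Big(g_{\sigma\kappa}g^{\mu\nu}\big(\Gamma(g)-\Gamma(g^0)\big)^\kappa_{\mu\nu},\
g^{\mu\nu}\nabla^0_\mu(A-A^0)_\nu\Big),\qquad Z=(Z_\sigma,Z^M)=\Ups-\theta.$$
Here $\nabla^0$ is the connection of $g^0$. The \emph{reduced system} for $w=(\Phi-\Phi^0,\psi)$ is
\begin{equation}\label{reduced}
\begin{aligned}
\Ric_{\mu\nu}-\Lambda g_{\mu\nu}-\nabla_{(\mu}Z_{\nu)}&=2T_{\mu\nu}-(\tr T)g_{\mu\nu},\\
\nabla^\mu F_{\mu\nu}+\nabla_\nu Z^M&=-\gq J_\nu,\\
(D+\gm)\big(D-\gm+\tfrac14\gamma^\sigma Z_\sigma\big)\psi&=0.
\end{aligned}
\end{equation}
The Dirac equation is squared to avoid a loss of derivatives; compare \cite{Ch,LMZ}.

\begin{lemma}\label{L-red}
Let $g$ be close to $g_{b_0}$.

1) The system \eqref{reduced} is equivalent to one of the form
$g^{\mu\nu}\pa_\mu\pa_\nu w=\mathcal F(t,x,w,\pa w)$ with $\mathcal F$ smooth.

2) Suppose that a smooth solution on $[0,t_1]\times X$ satisfies $Z=0$, the Dirac equation and the
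constraints at $t=0$. Then $Z\equiv0$ and the solution satisfies \eqref{EMD}.
\end{lemma}

\begin{proof}
1) The second order terms of the first two equations are
$-\frac12g^{\kappa\sigma}\pa_\kappa\pa_\sigma g_{\mu\nu}$ and
$g^{\kappa\sigma}\pa_\kappa\pa_\sigma A_\nu$. For the third equation we use
$$g(\nabla_\mu e_i,e_j)=g(\pa_\mu e_i,e_j)+\tfrac12(\pa_\mu g)(e_i,e_j)
+\tfrac12(\pa_\nu g_{\sigma\mu}-\pa_\sigma g_{\mu\nu})e_i^\nu e_j^\sigma.$$
The frame is a pointwise function of $g$, so the first two terms are linear in $\pa_\mu g$. By the
anticommutation relations, the last term contributes to $D$ the matrix
$$-\tfrac18\gamma^\mu\gamma^\nu\gamma^\sigma(\pa_\nu g_{\sigma\mu}-\pa_\sigma g_{\mu\nu})
=-\tfrac14\gamma^\sigma g_{\sigma\kappa}g^{\mu\nu}\Gamma^\kappa_{\mu\nu}
+\tfrac18\gamma^\sigma g^{\mu\nu}\pa_\sigma g_{\mu\nu}.$$
Therefore
$$D+\tfrac14\gamma^\sigma Z_\sigma=\gamma^\mu\big(\pa_\mu+\mathcal S(g)[\pa_\mu g]\big)
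+\text{(a function of $t,x,g,A$)},$$
where $\mathcal S(g)$ is a linear map from symmetric tensors to matrices. The second order terms of
the third equation are thus
$g^{\mu\nu}\pa_\mu\pa_\nu\psi+\mathcal S(g)[g^{\mu\nu}\pa_\mu\pa_\nu g]\psi$. We eliminate the last
of them using the first equation.

2) The spinor $(D-\gm+\frac14\gamma^\sigma Z_\sigma)\psi$ solves a homogeneous Dirac equation with
zero data, so it vanishes. Hence $\Psi:=(D-\gm)\psi=-\frac14\gamma^\sigma Z_\sigma\psi$. By the
Noether identities of the Dirac action, the quantities $\nabla^\mu J_\mu$ and
$\nabla^\mu T_{\mu\nu}-F_\nu{}^\kappa(\nabla^\mu F_{\mu\kappa}+\gq J_\kappa)$ are real-linear in
$(\Psi,\nabla\Psi)$, and so in $(Z,\nabla Z)$. We take the divergence of the second equation and of
the trace-reversed first equation. This gives
\begin{equation}\label{CP}
\Box Z^M=\ldots,\qquad
\Box Z_\nu+\Ric_\nu{}^\kappa Z_\kappa-4F_\nu{}^\kappa\nabla_\kappa Z^M=\ldots,
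\end{equation}
where the omitted terms are linear in $(Z,\nabla Z)$ and vanish if $\psi=0$. At $t=0$ we have
$Z=0$, and comparing \eqref{reduced} with the constraints gives $\pa_tZ=0$. So $Z\equiv0$ and
$\Psi\equiv0$. No boundary condition is needed, because $\R\times\pa X$ is spacelike and outgoing.
\end{proof}

Let $L_b$ be the linearization at $w=0$ of the system in part 1), with $\Phi^0=\Phi_b$ and
$\theta=0$. It acts on $u=(h,B,\psi)$, where $h$ and $B$ are the variations of $g$ and $A$. It is the
direct sum of an operator on $(h,B)$ and of $(D_b+\gm)(D_b-\gm)$. The linearization of $\Ups$ is
$$\Ups_bu=\big(\nabla^\mu h_{\mu\sigma}-\tfrac12\nabla_\sigma\tr h,\ \nabla^\mu B_\mu\big).$$
Let $\tilde L_b$ be the operator on the left of \eqref{CP}, evaluated at $\Phi_b$. Linearizing the
derivation of \eqref{CP} shows that
\begin{equation}\label{inter}
L_bu=0\quad\Longrightarrow\quad\tilde L_b\Ups_bu=0.
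\end{equation}

\section{Resolvent and resonance expansion.}\label{s-res}

\subsection{Statement of results.}
Let $L=\Box_{g_b}+R^\mu\nabla_\mu+R_0$ be a stationary operator on a vector bundle with connection.
Along a null geodesic with affine tangent $k$, its \emph{transport equation} is
$2\nabla_kv+k_\mu R^\mu v=0$. We say that $L$ has \emph{polynomial transport} if the solutions
satisfy $|v(t)|\le C(1+|t|)^C|v(0)|$ for all $t\in\R$, uniformly over the geodesics in $\cT$.

\begin{proposition}\label{P-transport}
For every subextremal $b$, the operators $L_b$ and $\tilde L_b$ have polynomial transport.
\end{proposition}

Without rotation the corresponding condition was verified in \cite{Hi18}, and for the vacuum
equations in \cite{HPV}. We prove the proposition in Section \ref{ss-transport}. It allows us to use
the following result, which is the part of the microlocal theory that we quote. Put
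$L(\lambda)=e^{i\lambda t}Le^{-i\lambda t}$, acting on functions of $x$.

\begin{proposition}\label{P-micro}
Let $P_b$ be a smooth family of stationary operators with principal part
$g_b^{\mu\nu}\pa_\mu\pa_\nu$, and let $P_{b_0}$ have polynomial transport. There exist $\alpha_0>0$
and $s_*$ such that the following holds for $s\ge s_*$, $C_1>0$ and $b$ near $b_0$.

1) The inverse $P_b(\lambda)^{-1}:H^{s-1}(X)\to H^s(X)$ continues meromorphically to
$\Im\lambda>-\alpha_0$. Its poles have finite rank and are the resonances.

2) There is $C_2$ such that its norm is at most $C|\lambda|^s$ for $-\alpha_0<\Im\lambda\le C_1$ and
$|\Re\lambda|\ge C_2$.

3) Let $\mathcal V$ be a compact rectangle in $\Im\lambda>-\alpha_0$ with no resonance of $P_{b_0}$
on $\pa\mathcal V$. Then, for $b$ near $b_0$, the inverse is uniformly bounded on $\pa\mathcal V$. The
span of the generalized modes with frequencies in $\mathcal V$ has constant dimension, and it has a
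basis depending continuously on $b$ in any given Sobolev norm.
\end{proposition}

This is the theory of \cite[\S2]{Va}, in the form given in \cite[\S5.1]{HV18}; part 3) is the
perturbation theory of \cite[\S5.1.2]{HV18}. It is applied there to slowly rotating Kerr-de Sitter
metrics, and in \cite{PV,HPV} to all subextremal ones. It depends on the operator only through the
following hypotheses, which we now check.

\begin{itemize}
\item[(a)] The slices are spacelike, and the boundary is spacelike and outgoing. This was shown in
Section \ref{ss-coord}.
\item[(b)] The conormal bundles of the horizons are non-degenerate radial sets, and all other null
bicharacteristics behave as in part 3) of Lemma \ref{L-flow}. There is no trapping in $\tau=0$, which
is the characteristic set for fixed $\lambda$. All this is contained in Lemma \ref{L-flow}. The
threshold condition at the radial sets holds for large $s$.
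\item[(c)] The trapped set in $\tau=\pm1$ is compact, symplectic and normally hyperbolic, with smooth
stable and unstable manifolds. This is part 2) of Lemma \ref{L-flow}.
\item[(d)] For some inner product on the pull-back of the bundle to $\cT$, the skew-adjoint part of
the subprincipal operator is smaller than half the minimal expansion rate.
\end{itemize}

Hypotheses (c) and (d) are those of the estimate at the trapped set, see \cite[Theorem 1]{Dy16},
\cite[Theorem 4.5]{HV16} and, for inner products depending on the covector, \cite[\S\S2--3]{Hi17}.
To verify (d), let $v(t)$ solve the transport equation at $b_0$ with $v(0)=v$, and put
$$|v|_\epsilon^2=\int e^{-\epsilon\sqrt{1+t^2}}\chi_0(t/t_1)|v(t)|^2dt,$$
where $\chi_0\in C_0^\infty(\R;[0,1])$ equals $1$ near $0$. This is a smooth inner product. By the
polynomial bound, if $t_1$ is large, the derivative of $\log|v|^2_\epsilon$ along the transport has
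modulus at most $2\epsilon$. So (d) holds for small $\epsilon$. It is an open condition and persists
for $b$ near $b_0$.

\begin{proposition}[Resonance expansion]\label{P-exp}
There exist $\alpha>0$ and odd integers $5\le s_0<s_1$ such that the following holds for $P_b=L_b$
and for $P_b=\tilde L_b$, with $b$ near $b_0$. Let $\cR_b$ be the span of the generalized modes of
$P_b$ with $\Im\lambda>-\alpha$.

1) The space $\cR_b$ has a finite basis whose Cauchy data are continuous in $b$ for
$\|\cdot\|_{s_1}$. All frequencies in $\cR_{b_0}$ satisfy $\Im\lambda\ge0$.

2) For every smooth solution of $P_bu=0$ in $t\ge0$ there is a unique $\Pi_bu\in\cR_b$ with
\begin{equation}\label{exp}
\|(u-\Pi_bu)(t)\|_{s_0}\le Ce^{-\alpha t}\|u(0)\|_{s_1}.
\end{equation}

3) If $L_bu=0$, then $\Ups_b\Pi_bu=\tilde\Pi_b\Ups_bu$, where $\tilde\Pi_b$ belongs to $\tilde L_b$.
\end{proposition}

\begin{proof}
Fix an odd $s_0\ge\max(5,s_*)$ and put $s_1=2s_0+5$. By the standard energy estimate there is
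$\vk_0>0$ such that
\begin{equation}\label{lingrowth}
\|u(t)\|_{s_0}\le Ce^{\vk_0t}\|u(0)\|_{s_0}.
\end{equation}
Take $C_1>\vk_0$. By Proposition \ref{P-micro} we can choose $\alpha\in(0,\alpha_0)$ so that neither
operator has resonances in $-\alpha\le\Im\lambda<0$ at $b_0$. Part 1) follows from part 3) of that
proposition, with $\mathcal V=[-C_2,C_2]+i[-\alpha,C_1]$.

Let $\chi(t)$ be smooth, equal to $0$ for $t\le1/4$ and to $1$ for $t\ge3/4$. The function
$u_1=P_b(\chi u)$ has compact support in $t$. Its Fourier transform is entire, and for bounded
$\Im\lambda$ it satisfies
$$\|\hat u_1(\lambda)\|_{H^{s_0-1}}\le C(1+|\lambda|)^{s_0-s_1}\|u(0)\|_{s_1}.$$
We have
$$\chi u=\frac1{2\pi}\int_{\Im\lambda=C_1}e^{-i\lambda t}P_b(\lambda)^{-1}\hat u_1(\lambda)\,d\lambda.$$
This integral and its $t$-derivative converge absolutely in $H^{s_0}$, and we may move the contour to
$\Im\lambda=-\alpha$. The residues define $\Pi_bu$, and the new integral is bounded by the right side
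of \eqref{exp}. For $t\le1$ we also use \eqref{lingrowth} and write $\Pi_bu$ as an integral over
$\pa\mathcal V$.

An exponential polynomial with frequencies in $\Im\lambda>-\alpha$ that is
$\mathcal O(e^{-\alpha t})$ must vanish. This gives uniqueness. Together with \eqref{inter}, it also
gives 3).
\end{proof}

\subsection{Transport on the trapped set, proof of Proposition \ref{P-transport}.}\label{ss-transport}
Normalize a trapped geodesic by $|\tau|=1$. By Lemma \ref{L-flow} its tangent $k$ stays in a compact
set of non-zero vectors, and the affine parameter is comparable to $t$.

Parallel transport preserves the flag $\R k\subset k^\perp\subset\R^4$. On the three successive
quotients it preserves the norms $|ck|=|c|$, $g(v,v)^{1/2}$ and $|g(v,k)|$. By compactness these are
uniformly equivalent to the Euclidean ones. The transport equation is thus block triangular, with
bounded coefficients and bounded diagonal evolution, and parallel transport grows at most
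polynomially.

The transport for $(D_b+\gm)(D_b-\gm)$ is the lift of parallel transport to spinors, times a phase.
The transport for $\tilde L_b$ is triangular, with parallel transport on the diagonal. Both are
therefore polynomial.

It remains to treat $(h,B)$. Choose a parallel frame $k,l,n_1,n_2$, with $l$ null, $g(k,l)=-1$, and
$n_1,n_2$ orthonormal and orthogonal to $k,l$. The components of $F=dA_b$ in this frame grow at most
polynomially. Up to terms of order zero, and with $\dot F=dB$, the equation $L_bu=0$ reads
\begin{align*}
\Box h_{\mu\nu}&=-4\big(\dot F_{\mu\kappa}F_\nu{}^\kappa+\dot F_{\nu\kappa}F_\mu{}^\kappa
-\tfrac12g_{\mu\nu}F^{\kappa\sigma}\dot F_{\kappa\sigma}\big),\\
\Box B_\nu&=F^{\kappa\sigma}\nabla_\kappa h_{\sigma\nu}
+\big(\nabla_\mu h^{\mu\sigma}-\tfrac12\nabla^\sigma\tr h\big)F_{\sigma\nu}.
\end{align*}
Put $\se^\sigma=k_\kappa F^{\kappa\sigma}$, which is orthogonal to $k$. Put also $z=B(k)$,
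$\upsilon=h(k,\cdot)-\frac12(\tr h)k$ and $(FB)_\mu=F_{\mu\sigma}B^\sigma$. The transport equations are
\begin{gather*}
\nabla_kh=-2S,\qquad 2\nabla_kB_\nu=\se^\sigma h_{\sigma\nu}+\upsilon^\sigma F_{\sigma\nu},\\
S=k\otimes FB+FB\otimes k+B\otimes\se+\se\otimes B-B(\se)g.
\end{gather*}
We have $\tr S=0$, $S(k,\cdot)=z\se$ and $h(\se,k)=\upsilon(\se)$. Hence
$$\nabla_kz=0,\qquad\nabla_k\upsilon=-2z\se,$$
and $z,\upsilon$ grow at most polynomially.

Let $B_i,\se_i,h_{ij}$ be the components along $n_1,n_2$, and let $\mathring h_{ij}$ be the trace-free
part of $h_{ij}$. Since $h(k,n_i)=\upsilon(n_i)$ and $h_{11}+h_{22}=2\upsilon(l)$, we find
$$\nabla_k\mathring h_{ij}=-2(B_i\se_j+B_j\se_i-\delta_{ij}B_m\se_m),\qquad
2\nabla_kB_i=\mathring h_{ij}\se_j+\mathcal O(|F||\upsilon|).$$
The homogeneous part of this system conserves $\sum\mathring h_{ij}^2+8\sum B_i^2$. (It describes the
conversion between gravitational and electromagnetic waves, see \cite{Ge}.) So $\mathring h_{ij}$ and
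$B_i$ grow at most polynomially. The tensor $S$ depends on $B$ only through $k\wedge B$, that is,
through $z$ and $B_i$. Integrating once more, we obtain a polynomial bound for all of $h$, and then
for all of $B$. \qed

\section{Absence of non-decaying Dirac modes.}\label{s-dirac}

We use the theorem of Belgiorno and Cacciatori \cite{BC}: in the exterior of a KN-dS black hole, the
massive charged Dirac equation has no non-zero solution of the form
$e^{-i\lambda\hat t}\psi_0(r,\vt,\hat\vp)$, $\lambda\in\R$, with finite total flux of $J$ through
$\{\hat t=0\}$.

The reason is short. In the notation of \cite[\S1.1 and \S11]{Ia}, an azimuthal mode of such a
solution is square integrable in the Regge-Wheeler variable $x$ and is annihilated by
$$\Gamma^1D_x+\mathfrak b(x)\Gamma^0+c(x,k)-\lambda+\mathfrak a(x)A_k(\lambda).$$
Here $c$ is real and $\mathfrak a,\mathfrak b$ are integrable. The angular operator $A_k(\lambda)$ is
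self-adjoint, has compact resolvent and anticommutes with $\Gamma^0,\Gamma^1$. On each eigenspace of
$A_k(\lambda)^2$ we get an ordinary differential equation whose matrix is skew-Hermitian up to an
integrable term. Its non-zero solutions are bounded away from zero, so they are not square integrable.

\begin{proposition}\label{P-dirac}
For subextremal $b$, the operator $(D_b+\gm)(D_b-\gm)$ has no generalized modes with
$\Im\lambda\ge0$.
\end{proposition}

\begin{proof}
The leading term of a generalized mode is a quasi-normal mode. So it suffices to show that a
quasi-normal mode $\psi$ of $D_b-\gm$ with $\Im\lambda\ge0$ vanishes, for either sign of $\gm$. We may
assume that $\psi$ is an eigenvector of the generator of rotations about the axis.

The current $J$ is future causal and divergence free, and $J^t\asymp|\psi|^2$. At $t=0$ put
$j(r)=\int_{\mathbb S^2}J^r\rho^2d\omega$. Then
$$j'(r)=-2\Im\lambda\int_{\mathbb S^2}J^t\rho^2d\omega\le0.$$
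For $r<r_-$ we have $J^r\le0$, and for $r>r_+$ we have $J^r\ge0$. Both inequalities are strict where
$\psi\ne0$, because $dr$ is timelike there. Since $j$ is non-increasing, it follows that $j\equiv0$
and that $\psi=0$ beyond the horizons.

If $\Im\lambda>0$, then $j'=0$ gives $\psi=0$. If $\lambda$ is real, then $\psi$ is a mode in $\hat t$
with a real frequency. As $\psi$ vanishes on the horizons, the density
$J(d\hat t)=J^t+f(r^2+a^2)J^r/\Delta_r$ is bounded in the exterior. The flux through $\{\hat t=0\}$ is
therefore finite, and $\psi=0$ by \cite{BC}.
\end{proof}

A solution of the Dirac equation also solves its square. So Propositions \ref{P-exp} and
\ref{P-dirac} prove part 1) of Theorem \ref{Th3}.

\section{The non-decaying gravitational and electromagnetic modes.}\label{s-lin}

From now on $b_0$ is mode stable. We regard spinors as real vectors and consider real solutions.

\begin{proposition}\label{P-lin}
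There exist $\beta^1,\dots,\beta^m\in\R^5$ and smooth pairs $V_b^1,\dots,V_b^m$ on
$[0,\infty)\times X$, depending smoothly on $b$ near $b_0$, with the following properties.

1) The fields $u_b^j=(\Phi_b'\beta^j+G_bV_b^j,\,0)$ satisfy $\Ups_bu_b^j=0$ and $L_bu_b^j=0$.

2) For every smooth solution of $L_bu=0$ there is $c\in\R^m$ such that $|c|\le C\|u(0)\|_{s_1}$ and
\begin{equation}\label{lin}
\Big\|\Big(u-\sum_jc_ju_b^j\Big)(t)\Big\|_{s_0}
\le Ce^{-\alpha t}\|u(0)\|_{s_1}+Ce^{\vk_0t}\|(\Ups_bu)(0)\|_{s_1}.
\end{equation}
\end{proposition}

\begin{proof}
Choose the basis $v_b^1,\dots,v_b^{m'}$ of $\cR_b$ in Proposition \ref{P-exp} so that
$v_{b_0}^1,\dots,v_{b_0}^m$ span the kernel of $\Ups_{b_0}$ in $\cR_{b_0}$. By Proposition
\ref{P-dirac}, elements of $\cR_{b_0}$ have no spinor component. Those in the kernel therefore solve
the linearized source-free Einstein-Maxwell equations, and so does each of their frequency
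components. By mode stability,
$$v_{b_0}^j=(\Phi'_{b_0}\beta^j+G_{b_0}V^j,\,0),\qquad j\le m.$$

The operator
$$\Ups_bG_bV=\big(\Box V_1+\Ric V_1,\ \Box V_0+\operatorname{div}\iota_{V_1}dA_b\big)$$
is a wave operator. Let $V_b^j$ solve $\Ups_bG_bV_b^j=-\Ups_b\Phi_b'\beta^j$ with the Cauchy data of
$V^j$. Then $u_b^j$ solves the linearized equations and satisfies the gauge condition, which proves
1). By uniqueness $u_{b_0}^j=v_{b_0}^j$.

By \eqref{exp} at $t=0$, the data of $\Pi_bu_b^j-v_b^j=\Pi_b(u_b^j-v_b^j)$ tend to zero in
$\|\cdot\|_{s_0}$ as $b\to b_0$. So the elements $\Pi_bu_b^j$, $j\le m$, and $v_b^j$, $j>m$, form a
basis of $\cR_b$ that is continuous at $b_0$. Define $c$ by
$$\Pi_bu=\sum_{j\le m}c_j\Pi_bu_b^j+v,\qquad v\in\operatorname{span}\{v_b^j;\ j>m\}.$$
Then $|c|\le C\|u(0)\|_{s_1}$.

An exponential polynomial is determined by its values on $[0,1]$. So the functions
$\Ups_{b_0}v_{b_0}^j$, $j>m$, are linearly independent in $L^2([0,1]\times X)$, and by continuity
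this remains true, uniformly, for nearby $b$. Part 3) of Proposition \ref{P-exp} gives
$\Ups_b\Pi_bu_b^j=0$ and $\Ups_bv=\tilde\Pi_b\Ups_bu$. Hence
$$\|v(0)\|_{s_0}\le C\|\Ups_bv\|_{L^2([0,1]\times X)}\le C\|(\Ups_bu)(0)\|_{s_1}.$$
Finally,
$$u-\sum_jc_ju_b^j=(1-\Pi_b)\Big(u-\sum_jc_ju_b^j\Big)+v,$$
and \eqref{lin} follows from \eqref{exp} and \eqref{lingrowth}.
\end{proof}

Let $\chi(t)$ be the cut-off from the proof of Proposition \ref{P-exp}. For small $c\in\R^m$ put
$\beta=\sum c_j\beta^j$, $V=\sum c_jV_b^j$ and
\begin{equation}\label{control}
\Phi^0=\Phi_{b+\chi(t)\beta},\qquad\theta=-\Ups_b\big(\chi\Phi_b'\beta+G_b(\chi V)\big).
\end{equation}
For $t\le1/4$ we have $(\Phi^0,\theta)=(\Phi_b,0)$. For $t\ge3/4$ we have
$(\Phi^0,\theta)=(\Phi_{b+\beta},0)$, by part 1) of Proposition \ref{P-lin}.

With this choice, and with $U=(c,w,\pa w)$, the reduced system takes the form
\begin{equation}\label{system}
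g^{\mu\nu}(t,x,c,w)\,\pa_\mu\pa_\nu w=\mathcal F_b(t,x,U).
\end{equation}
For small $U$ the coefficients are smooth, with derivatives bounded uniformly in $t\ge0$ and $b$. At
$U=0$ we have $g=g_b$ and $\mathcal F_b=0$.

\begin{lemma}\label{L-y}
Let $L_bu=0$ and $y=u-(\chi\Phi_b'\beta+G_b(\chi V),\,0)$. Then $(c,y)$ solves the linearization of
\eqref{system} with respect to $(c,w)$ at $(0,0)$.
\end{lemma}

\begin{proof}
The spinor equation decouples and does not involve $c$. Let $\mathcal E_b$ be the linearized
source-free Einstein-Maxwell operator, and put
$\mathcal D_bZ=(-\nabla_{(\mu}Z_{\nu)},\nabla_\nu Z^M)$. Since $\Ups(\Phi^0;\Phi^0)=0$ for every
$\Phi^0$, the first two equations in \eqref{reduced} linearize to
$$\mathcal E_b(y+\chi\Phi_b'\beta)+\mathcal D_b(\Ups_by-\theta)=0.$$
We have $\mathcal E_bG_b=0$ and $\Ups_by-\theta=\Ups_bu$. So the left side equals
$\mathcal E_bu+\mathcal D_b\Ups_bu$, which vanishes because $L_bu=0$.
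\end{proof}

\section{Energy estimate.}\label{s-energy}

The point of the next result is that $\vk$ and $\delta_0$ do not depend on $s$.

\begin{proposition}\label{P-energy}
There exist $\vk,\delta_0>0$ such that, for every odd $s\ge3$, smooth solutions of \eqref{system} with
$|U|\le\delta_0$ satisfy
\begin{equation}\label{energy}
|c|+\|w(t)\|_s\le C_s\exp\Big(\vk t+C_s\int_0^t\|U(t')\|_{L^\infty}dt'\Big)\big(|c|+\|w(0)\|_s\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $q=s-1$, so that $q$ is even and $\|U\|_{H^q}\asymp|c|+\|w\|_s$. All norms are taken on a slice.
Constants without a subscript do not depend on $q$.

\medskip\noindent{\bf Step 1. Products.}
By \eqref{system}, $\pa_tU$ is a smooth function of $(t,x,U)$ vanishing at $U=0$, plus a term linear
in $\pa_xU$. So time derivatives of $U$ can be exchanged for space derivatives without increasing the
total order. The Gagliardo-Nirenberg inequalities then give two bounds in $L^2(X)$.
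\begin{itemize}
\item A space-time derivative of $U$ of order $i$ is bounded by $C_i\|U\|_{H^i}$.
\item A product of two or more such derivatives, of total order at most $q$, is bounded by
$C_q\|U\|_{L^\infty}\|U\|_{H^q}$.
\end{itemize}

\noindent{\bf Step 2. Basic energy.}
Let $n$ be the field in \eqref{n}. For small $\delta_0$ it is timelike for $g$, and the slices and the
boundary remain spacelike. Let $\mathbb T[v]$ be the stress tensor of the scalar wave equation for
$g$, summed over the components of $v$, and put
$$\sE(v)=\int_X\big(\mathbb T[v](n,-\nabla t)+|v|^2\big)\sqrt{|g|}\,dx\asymp\|v\|_1^2.$$
The flux through $\pa X$ has a favorable sign, so
\begin{equation}\label{basic}
\frac d{dt}\sE(v)\le C\sE(v)-\int_X(g^{\mu\nu}\pa_\mu\pa_\nu v)\cdot nv\,\sqrt{|g|}\,dx.
\end{equation}
In particular $\sE_*=\sE(w)+|c|^2\asymp\|U\|^2_{L^2}$ satisfies $\sE_*'\le C\sE_*$.

\medskip\noindent{\bf Step 3. Commutation.}
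Let $\hat\cC$ be a second order operator on $\R\times\mathbb S^2$, commuting with $\pa_t$ and
$a\pa_\vp$, whose principal part is given by the quadratic form $\cC$. For $0\le k\le q$ let
$\sE_k=\sum_\cW\sE(\cW w)$, where the sum runs over the operators
$$\cW=\pa_r^k\cW',\qquad\cW'=\pa_t^i(a\pa_\vp)^l\hat\cC^j,\qquad k+i+l+2j=q.$$
Let $P=\rho^2g_b^{\mu\nu}\pa_\mu\pa_\nu$. Since $\tau,\ell,\cC$ Poisson commute with $p$, the
commutator $[P,\cW]$ equals $-k(\pa_rP)\pa_r^{k-1}\cW'$ modulo operators of order $q$. By \eqref{p},
$\pa_rp$ is $\Delta_r'\xi^2$ plus a combination of $\xi\tau,\ \xi\ell,\ \tau^2,\ \tau\ell,\ \ell^2$.

Put $v=\cW w$. Modulo lower order terms, the last five monomials produce first derivatives of the
functions that occur in $\sE_{k-1}$. The functions $\pa_tv$ and $a\pa_\vp v$ are also of this kind when
$k\geq1$. We set $\sE_{-1}=0$.

Now apply $\cW$ to \eqref{system} multiplied by $\rho^2$. The coefficients
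$g^{\mu\nu}-g_b^{\mu\nu}$ depend only on $(t,x,c,w)$ and vanish at $U=0$. So their commutator with
$\cW$ consists of products as in Step 1. The only term of $\cW\mathcal F_b$ that is neither such a
product nor of lower order is $(\pa\mathcal F_b/\pa(\pa w))\,\pa v$, and its coefficient does not
depend on $q$. Thus
$$\rho^2g^{\mu\nu}\pa_\mu\pa_\nu v=-k\Delta_r'\pa_rv+\mathcal G,$$
where
$$\|\mathcal G\|_{L^2}\le C\sE(v)^{1/2}
+C_q\big(\sE_{k-1}^{1/2}+\|U\|_{H^{q-1}}+\|U\|_{L^\infty}\|U\|_{H^q}\big).$$
By \eqref{n} and $f\Delta_r'\le0$,
$$k\Delta_r'\pa_rv\cdot nv\le C_qk\,|\pa_rv|\big(|\pa_tv|+|a\pa_\vp v|\big).$$
We insert this in \eqref{basic} and use Young's inequality. The result is
\begin{equation}\label{tri}
\sE_k'\le C_0\sE_k+C_q\big(\sE_{k-1}+\|U\|^2_{H^{q-1}}+\|U\|_{L^\infty}\|U\|^2_{H^q}\big),
\end{equation}
with $C_0$ independent of $q$ and $k$.

\medskip\noindent{\bf Step 4. Summation.}
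Consider a derivative of $w$ of order $q+1$. Since $q+1$ is odd, either the number of angular
derivatives is odd, or a factor $\pa_t$ or $\pa_r$ is present. So it is a first derivative of an
expression $\pa_r^k\pa_t^i\nabla_\omega^{2j}w$ with $k+i+2j=q$. The operator $\hat\cC$ is an elliptic
operator on $\mathbb S^2$ plus terms containing $\pa_t$. Elliptic estimates on the spheres and
induction on the number of angular derivatives give
$$\|U\|^2_{H^q}\le C_q\Big(\sum_k\sE_k+\|U\|^2_{H^{q-1}}\Big).$$
We also have $\|U\|^2_{H^{q-1}}\le\epsilon\|U\|^2_{H^q}+C_{q,\epsilon}\sE_*$ for every $\epsilon>0$.

Put $\mathfrak E=\sum_k\epsilon_1^k\sE_k+C'\sE_*$, so that $\mathfrak E\asymp\|U\|^2_{H^q}$ with
constants depending on $q$. Choose $\epsilon_1$ so small that the terms $\sE_{k-1}$ in \eqref{tri} add
at most $1$ to the growth rate. Then choose $\epsilon$ small and $C'$ large, so that the terms
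$\|U\|^2_{H^{q-1}}$ do the same. We obtain
$$\mathfrak E'\le(2\vk+C_q\|U\|_{L^\infty})\mathfrak E$$
with $\vk$ independent of $q$. Gr\"onwall's inequality gives \eqref{energy}.
\end{proof}

By local existence for quasilinear wave equations and \eqref{energy}, a smooth solution of
\eqref{system} can be continued as long as $|U|\le\delta_0/2$.

\section{Combination of both estimates.}\label{s-comb}

\subsection{One step.}
Increase $\vk$ so that $\vk\ge\max(\vk_0,\alpha)$. Put $s_2=s_1+2$ and
$\delta=\alpha/(12\vk)\le1/12$. Fix an odd $N>s_2$ so large that
\begin{equation}\label{N}
\Big(1+\frac1{2\delta}\Big)\frac{s_2-s_0}{N-s_0}<\frac\delta4.
\end{equation}
This is possible because $\vk$, and hence $\delta$, does not depend on $N$.

Smooth Cauchy data for $w=(\Phi-\Phi_b,\psi)$ are called \emph{admissible for $b$} if they satisfy
$\Ups(\Phi;\Phi_b)=0$, the Dirac equation and the constraints.

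\begin{proposition}\label{P-step}
Let $b$ be near $b_0$ and let $\ve$ be small. Suppose that the data are admissible for $b$ and that
\begin{equation}\label{hyp}
\|w(0)\|_{s_0}\le\ve,\qquad\|w(0)\|_N\le\ve^{-1/(2\delta)}.
\end{equation}
Put $\mu=\|w(0)\|_{s_2}$ and $T=(4\vk)^{-1}\log(1/\ve)$. Then $\mu\le\ve^{1-\delta/4}$, and there is
$c$ with $|c|\le C\mu$ for which the following holds.

1) The solution of \eqref{system} exists on $[0,T]\times X$, solves \eqref{EMD} and satisfies
$$\|w(t)\|_{s_0}\le C\mu e^{-\alpha t},\qquad\int_0^T\|U\|_{L^\infty}dt\le1.$$

2) Its data at $t=T$ are admissible for $b+\beta$ and satisfy \eqref{hyp} with $\ve^{1+\delta}$ in
place of $\ve$.
\end{proposition}

\begin{proof}
The bound on $\mu$ follows from \eqref{hyp} and \eqref{N} by interpolation. Let $u$ solve $L_bu=0$
with the same Cauchy data as $w$, and let $c$ be given by Proposition \ref{P-lin}. Note that
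$e^{\vk T}=\ve^{-1/4}$ and $e^{-\alpha T}=\ve^{3\delta}$.

As long as $|U|\le\ve^{1/2}$ and $t\le T$, the integral in \eqref{energy} is at most
$T\ve^{1/2}\le1$. So
\begin{equation}\label{mid}
|c|+\|w(t)\|_{s_2}\le Ce^{\vk t}\mu\le C\ve^{3/4-\delta/4}.
\end{equation}
For small $\ve$ this improves the bound on $|U|$. Hence the solution exists on $[0,T]$ and satisfies
\eqref{mid} there. By Lemma \ref{L-red} it solves \eqref{EMD} and $Z\equiv0$. In particular its data
at $t=T$ are admissible for $b+\beta$.

Near $t=0$ we have $\Ups(\Phi;\Phi_b)=0$. So $\Ups_bw$ and $\pa_t\Ups_bw$ are at least quadratic in
$w$ and its derivatives of order at most two. At $t=0$ the functions $u$ and $w$ have the same Cauchy
data, and by the equations $\pa_t^2(u-w)$ is at least quadratic as well. Therefore
$$\|(\Ups_bu)(0)\|_{s_1}\le C\mu^2.$$

Let $y$ be as in Lemma \ref{L-y}. It has the same Cauchy data as $w$, and it equals
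$u-\sum c_ju_b^j$ for $t\ge3/4$. So \eqref{lin} gives
$$\|y(t)\|_{s_0}\le Ce^{-\alpha t}\mu+Ce^{\vk t}\mu^2.$$
By Lemma \ref{L-y} and Taylor's formula, $L_b(w-y)$ is at least quadratic in
$(c,w,\pa w,\pa^2w)$. By \eqref{mid}, its norm in $H^{s_0-1}(X)$ is at most $Ce^{2\vk t}\mu^2$.
Duhamel's formula and \eqref{lingrowth} yield $\|(w-y)(t)\|_{s_0}\le Ce^{2\vk t}\mu^2$. Since
$e^{(2\vk+\alpha)T}\mu\le\ve^{1/4-\delta/4}\le1$, we conclude that
$$\|w(t)\|_{s_0}\le C\mu e^{-\alpha t},\qquad0\le t\le T.$$

At $t=T$ the right side is at most $C\ve^{1+11\delta/4}\le\ve^{1+\delta}$. Finally, \eqref{energy}
with $s=N$ gives
$$\|w(T)\|_N\le C\ve^{-1/4}\ve^{-1/(2\delta)}\le\ve^{-1/2}\ve^{-1/(2\delta)}
=(\ve^{1+\delta})^{-1/(2\delta)}.\qedhere$$
\end{proof}

\subsection{Proof of Theorems \ref{Th1} and \ref{Th2}.}
We first turn the initial data set into Cauchy data. At $t=0$ we take the lapse, the shift and
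$A(\pa_t)$ to be those of $\Phi_{b_0}$. The second fundamental form and the electric field determine
$\pa_tg_{ij}$ and $\pa_tA_i$. The condition $\Ups(\Phi;\Phi_{b_0})=0$ determines the remaining time
derivatives of $g$ and $A$, and the Dirac equation determines $\pa_t\psi$. These data are admissible
for $b_0$, and $\|w(0)\|_N\le\ve_0:=C\ve$. In particular \eqref{hyp} holds with $\ve_0$.

Put
$$\ve_{i+1}=\ve_i^{1+\delta},\qquad t_0=0,\qquad t_{i+1}=t_i+(4\vk)^{-1}\log(1/\ve_i).$$
Then $\ve_i=\ve_0e^{-\alpha t_i/3}$. We apply Proposition \ref{P-step} successively on the intervals
$[t_i,t_{i+1}]$, and obtain parameters $b_i$ and numbers $\mu_i=\|w(t_i)\|_{s_2}$.

We have $\mu_0\le\ve_0$. For $i\ge1$ we have
$\ve_i^{1-\delta/2}\le\ve_0^{(1+\delta)(1-\delta/2)}\le\ve_0$. Hence for all $i$
$$\mu_i\le(\ve_0\ve_i)^{1/2}=\ve_0e^{-\alpha t_i/6}.$$
Since $|b_{i+1}-b_i|\le C\mu_i$, the parameters stay within $C\ve_0$ of $b_0$. So the induction
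continues for all $i$, and $b_i$ converges to some $b$.

On both sides of $t_i$ we have $(\Phi^0,\theta)=(\Phi_{b_i},0)$. The pieces therefore form one smooth
solution of \eqref{EMD} on $[0,\infty)\times X$. It satisfies
\begin{equation}\label{low}
\|w(t)\|_{s_0}\le C\ve_0e^{-\alpha t/6}.
\end{equation}
The reference $\Phi^0$ changes only for $t\in[t_i,t_i+1]$, and then by $\mathcal O(\mu_i)$. So
$\Phi^0-\Phi_b$ and each of its derivatives is $\mathcal O(\ve_0e^{-\alpha t/6})$. This proves
\eqref{decay}.

For every odd $s$ and $t\in[t_i,t_{i+1}]$, Proposition \ref{P-energy} gives
$$1+\|w(t)\|_s\le C_se^{\vk(t-t_i)}(1+\|w(t_i)\|_s).$$
Only $\mathcal O(\log(2+t))$ intervals start before time $t$. Hence
$\|w(t)\|_s=\mathcal O(e^{(\vk+1)t})$ for all $s$. Interpolation with \eqref{low} shows that
$\|w(t)\|_s=\mathcal O(e^{-\alpha t/7})$ for all $s$, and the equation gives the same for the higher
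time derivatives. This proves Theorem \ref{Th2}, with $\alpha/7$ in place of $\alpha$, and with it
Theorem \ref{Th1}. \qed

\subsection{Proof of part 2) of Theorem \ref{Th3}.}
Here $\alpha$ is the rate in \eqref{decay}. By the Banach-Steinhaus theorem on $C^\infty(X)$, there is
$s$ such that solutions $\psi_1$ of the linear Dirac equation on $\Phi_b$ satisfy
$$\|\psi_1(t)\|_{L^2}\le Ce^{-\nu t}\|\psi_1(0)\|_{H^s}.$$
The nonlinear field solves $(D_b-\gm)\psi=(D_b-D)\psi$, and the coefficients of $D_b-D$ are
$\mathcal O(e^{-\alpha t})$ with all derivatives.

Suppose that $\psi$ and all its derivatives are $\mathcal O(e^{-\nu_1t})$. Duhamel's formula gives
$\|\psi(t)\|_{L^2}=\mathcal O(e^{-\nu_2t})$ for every $\nu_2<\min(\nu,\nu_1+\alpha)$. All higher norms
are bounded, so by interpolation and the equation the same holds for all derivatives. Starting from
$\nu_1=\alpha$, we reach any $\nu'<\nu$ in finitely many steps. \qed

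\end{document}
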